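\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HM}{\widehat{\mathit{HM}}}
\newcommand{\HMb}{\overline{\mathit{HM}}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Tors}{\operatorname{Tors}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{The topology of rationally convex domains and\\
contact type hypersurfaces in $4$--space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent
Every finite connected $2$--complex with positive first Betti number is shown
to be homotopy equivalent to a rationally convex domain in $\C^2$, whereas a
rationally convex domain with vanishing first Betti number must be acyclic.
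This determines all possible homology groups of such domains, and of
hypersurfaces of contact type in~$\R^4$.
\end{abstract}

\vspace{2mm}

\noindent {\bf Mathematics Subject Classification (2020).}
Primary 53D35; Secondary 32E20, 57R58, 57R65.

\vspace{2mm}

\noindent {\bf Keywords.} Contact surgery, Weinstein domain, rational
convexity, hypersurface of contact type, symplectic cobordism.

\section{Introduction}

A closed, connected hypersurface $M$ in $\R^4$, with its standard symplectic
form $\omega_0$, is of {\it contact type} if $\omega_0|_M=d\alpha$ for some
contact form $\alpha$ on~$M$. A {\it domain} will always be a compact,
connected $4$--manifold with smooth, connected boundary. A {\it Weinstein
domain} carries a symplectic form $d\lambda$ whose Liouville vector field
is gradient-like for a Morse function having the boundary as its regular
maximal level. By a {\it Weinstein domain in}~$\R^4$ we mean one that is
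symplectically embedded there. Its boundary is then of contact type.

A compact subset of $\C^2$ is {\it rationally convex} if its complement is a
union of algebraic curves. As in \cite{ciel15,mato22}, the term
{\it rationally convex domain} includes the requirement that the boundary be
strictly pseudoconvex. Cieliebak and Eliashberg~\cite{ciel15}, building on
work of Duval--Sibony~\cite{dusi95} and Nemirovski, showed that up to smooth
isotopy these are precisely the Weinstein domains in~$\R^4$.

Ding and Geiges~\cite{dige04} proved that contact $(\pm 1)$--surgeries
generate all closed contact $3$--manifolds from the standard sphere. A
contact $(-1)$--surgery is the effect of attaching a Weinstein
$2$--handle~\cite{wein91}, and a contact $(+1)$--surgery along the belt
circle removes that handle again. Since every knot has a Legendrian
approximation, any finite connected $2$--complex is homotopy equivalent to an
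abstract Weinstein domain. The problem addressed here is which of the
manifolds so constructed can be found inside~$\R^4$. In the language of
complex analysis this is Nemirovski's question, see~\cite{ciel15}, about the
topological constraints imposed by rational convexity.

In $\C^n$ with $n\geq 3$ the answer is known: any domain made of handles of
index at most $n$ is isotopic to a rationally convex one~\cite{ciel15}. In
$\C^2$ the known results concern special families. Nemirovski and
Siegel~\cite{nesi16} decided which disc bundles over surfaces are rationally
convex. They found two strictly pseudoconvex ones that are not, over the
projective plane and the Klein bottle. Mark and Tosun~\cite{mato22} proved
that no Brieskorn homology sphere with its standard orientation is of contact
type in~$\R^4$; see also~\cite{mato25}. They ask whether any rational
homology sphere other than $S^3$ occurs~\cite[Question~1.5]{mato22}, following
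a conjecture of W.~Chen.

We shall see that the first Betti number separates a flexible case from a
rigid one. Homology is taken with integer coefficients unless stated
otherwise, and a space is {\it acyclic} if it has the homology of a point.

\begin{thm}
\label{thm:main}
{\rm (a)} Every finite connected $2$--complex $P$ with $b_1(P)>0$ is homotopy
equivalent to a Weinstein domain in $\R^4$, and to a rationally convex domain
in~$\C^2$.

{\rm (b)} Let $W$ be a domain in $\R^4$ with boundary of contact type, or a
rationally convex domain in~$\C^2$. If $b_1(W)=0$, then $W$ is acyclic.
\end{thm}

Thus any finitely presented group with infinite abelianisation is the
fundamental group of a rationally convex domain in $\C^2$, whereas a simply
connected rationally convex domain is contractible. The wedge of a circle with
any number of $2$--spheres occurs, but a single $2$--sphere does not. In
particular, Gompf's strictly pseudoconvex domains in $\C^2$ with the homotopy
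type of~$S^2$ \cite{gomp13} are not even homotopy equivalent to rationally
convex ones.

Gromov~\cite{grom85} showed that a closed Lagrangian submanifold of $\R^{2n}$
has $b_1>0$. Part~(b) extends this, for $n=2$, to the skeleton of any
Weinstein domain, however singular, provided that it has some reduced
homology. By~\cite{ciel15} there is no such extension for $n\geq 3$.

The two parts together give the following classification.

\begin{cor}
\label{cor:main}
{\rm (i)} Let $P$ be a finite connected $2$--complex whose fundamental group
is not a nontrivial perfect group. Then $P$ is homotopy equivalent to a
rationally convex domain in $\C^2$ if and only if $b_1(P)>0$ or $P$ is
contractible.

{\rm (ii)} Finitely generated abelian groups $A_1,A_2$ are the groups $H_1,H_2$
of a rationally convex domain in $\C^2$ if and only if either $A_1=A_2=0$, or
$A_1$ is infinite and $A_2$ is free. The same holds for domains in $\R^4$
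with boundary of contact type.

{\rm (iii)} The first homology groups of hypersurfaces of contact type in
$\R^4$ are precisely the trivial group and the groups $\Z^k\oplus T\oplus T$
with $k\geq 1$ and $T$ finite abelian.
\end{cor}

\noindent {\bf Proof.}
An acyclic complex has perfect fundamental group, and it is contractible if
that group is trivial. The contractible case is realised by the ball.
This gives~(i).

Let $W\subset\R^4$ be any domain, $M=\partial W$, and $Z=B\setminus\Int W$,
where $B$ is a large ball. The Mayer--Vietoris sequence and Alexander duality
give
\begin{equation}
\label{eq:duality}
H^i(M)\cong H^i(W)\oplus H^i(Z),\qquad H^i(Z)\cong H_{3-i}(W)
\qquad (i=1,2),
\end{equation}
the first isomorphism being induced by restriction. Also $H_3(W)=0$, since
$Z$ is connected. In particular $H_2(W)\cong H^1(Z)$ is free, so the condition
in (ii) is necessary by Theorem~\ref{thm:main}(b). For sufficiency, apply
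Theorem~\ref{thm:main}(a) to a wedge of circles, $2$--spheres and Moore
complexes $S^1\cup_n D^2$. Finally,
\[ H_1(M)\cong H^2(W)\oplus H_1(W)\cong\Z^{b_1(W)+b_2(W)}\oplus T\oplus T,
\qquad T=\Tors H_1(W),\]
so (iii) follows from~(ii).

\vspace{2mm}

For smooth hypersurfaces the shape $\Z^k\oplus T\oplus T$ goes back to
Hantzsche~\cite{hant38}, and there $k=0$, $T\neq 0$ is possible. By (iii), a
rational homology sphere of contact type has to be an integral homology
sphere. This includes the example of Nemirovski and Siegel over the projective
plane, to which the obstruction of~\cite{mato22} does not apply.

The homology classification is complete, but the homotopy classification has
one gap: we do not know whether an acyclic rationally convex domain in $\C^2$
can have nontrivial fundamental group. Nor do we classify diffeomorphism
types. The Klein bottle example of~\cite{nesi16} shows that these are subject
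to further constraints even when $b_1>0$.

Part (a) is proved in Sections~\ref{section:handles} to~\ref{section:model}.
We construct one explicit sequence of Weinstein domains $W_m$ in $\R^4$, and
obtain all the required domains from these by handle slides and contact
$(+1)$--surgeries. The smooth prototype is Stallings's theorem on embedding
complexes up to homotopy type, see~\cite{drre93}. Producing subdomains by
sliding and then removing Weinstein handles is familiar from higher
dimensions, cf.~\cite{lasy23}.

Part (b) is proved in Sections~\ref{section:floer} and~\ref{section:double}.
Like Mark and Tosun, who use a theorem of Echeverria~\cite{eche20}, we follow
the contact invariant through the cobordism~$Z$. The additional points are that
$Z$ is exact when $b_1(W)=0$, which gives control over all its spin$^c$
structures, and that contact $(-1)$--surgery constrains the action of
$H_1(M)$ on the contact invariant. Both facts are then tested on the double
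of~$Z$. Doubles are used in a similar spirit for ribbon cobordisms
in~\cite{dlvw22}.

\section{Weinstein domains in $\R^4$}
\label{section:handles}
Our reference for Weinstein domains, their handle decompositions and their
homotopies is~\cite{ciel12}. Call a Weinstein domain {\it embeddable} if it
has a symplectic embedding into $(\R^4,\omega_0)$. Because of the dilations
of~$\R^4$, an embedding that multiplies the symplectic form by a positive
constant is just as good.

The link with complex analysis is the case $n=2$ of
\cite[Thm.~1.5(b)]{ciel15}, combined with the fact that every Weinstein
structure is homotopic to one coming from a Stein
structure~\cite[Thm.~13.5]{ciel12}.

\begin{prop}[Cieliebak--Eliashberg]
\label{prop:CE}
A domain in $\C^2=\R^4$ is smoothly isotopic to a rationally convex domain if
and only if it is smoothly isotopic to a Weinstein domain in~$\R^4$.
\end{prop}

So only the symplectic assertions of Theorem~\ref{thm:main} have to be proved.
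We need two standard facts about embeddings.

\begin{lem}
\label{lem:embed}
{\rm (i)} A Weinstein domain homotopic to an embeddable one is embeddable.

{\rm (ii)} Let $V$ be a Weinstein domain in $\R^4$, with Liouville form
$\lambda$ defined on a neighbourhood of~$V$. Let $D_1,\ldots ,D_m$ be disjoint
embedded Lagrangian discs with $D_j\cap V=\partial D_j$, such that
$\lambda|_{D_j}$ vanishes near $\partial D_j$. Then the result $V'$ of
attaching Weinstein $2$--handles to $V$ along the Legendrian knots
$\partial D_j$ is embeddable.
\end{lem}

\noindent {\bf Proof.}
(i) Homotopic domains $W,W'$ have symplectomorphic
completions~\cite[Prop.~11.8]{ciel12}. The backward Liouville flow in the
completion of $W$ carries the compact set $W'$ into~$W$, and it scales the
symplectic form by a constant.

(ii) The Liouville field is tangent to $D_j$ near $\partial D_j$. Its flow
therefore extends the identity of $V$ to a symplectomorphism between
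neighbourhoods of $V$ in $V'$ and in~$\R^4$ that matches the cores of the new
handles with the~$D_j$. By the relative Lagrangian neighbourhood theorem, the
germ of this map extends to a symplectic embedding of a neighbourhood of the
union of $V$ and the cores. This union contains the skeleton of~$V'$, so the
backward Liouville flow carries all of $V'$ into that neighbourhood.

\section{Handle slides and presentations}
\label{section:slides}
Let $H$ be obtained from the standard $4$--ball by attaching Weinstein
$1$--handles, and $W$ from $H$ by attaching Weinstein $2$--handles along an
oriented Legendrian link $K_1\cup\ldots\cup K_k\subset\partial H$.
Given a free group $F$ and elements $r_1,\ldots ,r_k\in F$, we say that $W$
{\it realises} $(F;r_1,\ldots ,r_k)$ if some isomorphism $\pi_1(H)\cong F$
takes the free homotopy class of each $K_i$ to the conjugacy class of~$r_i$.
For any choice of basis of $F$, the domain $W$ is then homotopy equivalent to
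the $2$--complex of the presentation with relators~$r_i$.

Omitting the $i$th $2$--handle gives a subdomain of $W$ that realises the
list without~$r_i$. On the boundary this is a contact $(+1)$--surgery along
the belt circle~\cite[Section~3]{dige04}. Clearly the subdomain is embeddable
if $W$ is.

The next proposition follows from the Legendrian handle slides
of~\cite{dige09}. We include the argument, because it matters that all
conjugates and both signs are available.

\begin{prop}
\label{prop:slide}
Suppose that $W$ realises $(F;r_1,r_2,\ldots ,r_k)$, and that $r_1'$ is
congruent to $r_1$ modulo the normal closure of $r_2,\ldots ,r_k$. Then a
Weinstein domain homotopic to $W$ realises $(F;r_1',r_2,\ldots ,r_k)$.
\end{prop}

\noindent {\bf Proof.}
By induction we may assume $r_1'=r_1wr_j^{\pm 1}w^{-1}$ with $j\neq 1$ and
$w\in F$. Attach all $2$--handles except the first. Write $M'$ for the
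resulting boundary and $L_2,\ldots ,L_k\subset M'$ for the Legendrian belt
circles. Their complement is identified with the complement of
$K_2\cup\ldots\cup K_k$ in $\partial H$. Its fundamental group maps
onto~$F$, and a meridian of $L_j$ maps to a conjugate of~$r_j^{\pm1}$.

A Legendrian isotopy of $K_1$ in $M'$ changes $W$ by a homotopy. If the
isotopy passes $K_1$ once transversely through $L_j$, along an arc $\gamma$
from $K_1$ to~$L_j$, then $r_1$ is multiplied by a conjugate
of~$r_j^{\pm 1}$. The conjugating element is determined by $\gamma$ and can be
prescribed. It remains to find such an isotopy with either sign.

Take $\gamma$ to be Legendrian, and not tangent to $K_1$ or $L_j$ at its
ends. Identify a neighbourhood of~$\gamma$, preserving coorientations, with a
neighbourhood of the segment $\{ x=z=0,\ 0\leq y\leq 1\}$ in
$(\R^3,dz-y\, dx)$. The fronts of $K_1$ and $L_j$ are graphs through the origin
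of the $(x,z)$--plane with slopes $0$ and~$1$. After a change of coordinates
in that plane they are $z=0$ and $z=x$.

Choose a bump function $g\geq 0$, supported in $0<x<\varepsilon$, with
$-\varepsilon<g'<1+\varepsilon$, such that the only critical point of $g(x)/x$
with value $\geq 1$ is a nondegenerate maximum with value~$>1$. The fronts
$z=sg(x)$, $s\in [0,1]$, define a Legendrian isotopy of $K_1$ close
to~$\gamma$. It meets $L_j$ where $sg(x)=x$ and $sg'(x)=1$. This happens
exactly once, and the intersection is transverse.

Now modify $\gamma$ near its end so that it arrives at $L_j$ from the opposite
direction in the contact plane. This reverses the orientation of $L_j$
relative to the $x$--axis of the model, and leaves that of $K_1$ unchanged.
Hence it reverses the sign of the crossing. The conjugating element changes at
most by a power of~$r_j$, which has no effect.

\section{The domains $W_m$}
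\label{section:model}
Let $F_m$ be the free group on $t,x_1,\ldots ,x_m$, and $N_m$ the normal
closure of $x_1,\ldots ,x_m$. In other words, $N_m$ consists of the words
in which $t$ has exponent sum zero.

\begin{prop}
\label{prop:model}
For each $m\geq 1$ there is an embeddable Weinstein domain $W_m$ with the
following property. For any $r_1,\ldots ,r_m\in N_m$, some Weinstein domain
homotopic to $W_m$ realises $(F_m;x_1,\ldots ,x_m,r_1,\ldots ,r_m)$.
\end{prop}

The idea is to start from the product of a planar bouquet of $m$ circles with
one further circle. This is a union of $m$ Lagrangian tori. To each torus we
attach the Lagrangian disc known from the mutation of the Clifford torus. In
order to keep track of the Liouville form, we describe the bouquet by a
subharmonic function.

Put $C_m=\C\setminus\{ z^m=1\}$ and
\[ f(r)=\frac{r^2}{4}-\frac{\log r}{2},\qquad f'(r)=\frac{r^2-1}{2r}.\]
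Let $\chi$ be a cut-off function supported in $(1/2,2)$ and equal to $1$
near~$1$. Define
\[ u_m(z)=\frac{|z^m-1|^2}{4}+\varepsilon\,\chi (|z^m-1|)\, |z|^2,\qquad
\varphi_m(z)=u_m(z)-\frac{\log |z^m-1|}{2}.\]

\begin{lem}
\label{lem:morse}
For small $\varepsilon>0$ the function $u_m$ is strictly subharmonic
on~$\C$, and $\varphi_m$ is an exhausting Morse function on $C_m$ whose
critical points are a minimum at $0$ and $m$ saddles on a common level.
\end{lem}

\noindent {\bf Proof.}
The first summand of $u_m$ is subharmonic, and strictly so for $z\neq 0$. The
second has compact support and equals $\varepsilon |z|^2$ near~$0$. This proves
the first claim. Clearly $\varphi_m$ is exhausting. It has a nondegenerate
minimum at $0$, since $\varphi_m(z)\geq \varphi_m(0)+\varepsilon |z|^2$ nearby.

For small $\varepsilon$, all critical points lie in the neighbourhood of
$\{ |z^m-1|=1\}$ where $\chi=1$. Away from $0$ we use the local coordinate
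$\zeta =z^m$, in which
\[ \varphi_m=f(|\zeta -1|)+h(|\zeta |),\qquad h(\rho )=\varepsilon\rho^{2/m}.\]
The gradients of the two summands are real multiples of $\zeta -1$ and
of~$\zeta$, and the second is nonzero. So $\zeta$ is real at a critical point.
For real $\zeta<1$ the derivatives of both summands have the sign of~$\zeta$.
There remains a neighbourhood of $\zeta =2$, where the equation
$f'(\zeta -1)+h'(\zeta )=0$ has exactly one solution, because $f''>0$. The
Hessian at this point is diagonal, with entries
\[ f''(\zeta -1)+h''(\zeta )>0\quad\mbox{and}\quad
h'(\zeta )\Bigl( \frac{1}{\zeta}-\frac{1}{\zeta -1}\Bigr) <0.\]
Its $m$ preimages in the $z$--plane are the saddles.

\vspace{2mm}

\noindent {\bf Proof of Proposition~\ref{prop:model}.}
Write $d^cu=du\circ i$, and equip $\C^2$ with the K\"ahler form
$\omega =-dd^c\bigl( u_m(z)+u_1(w)\bigr)$. This is a product of area forms.
By Moser's theorem, applied in each factor, any bidisc in $(\C^2,\omega )$
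embeds symplectically into $(\R^4,\omega_0)$. So we may apply
Lemma~\ref{lem:embed} in $(\C^2,\omega )$.

The logarithmic terms being harmonic, the function
$\varphi =\varphi_m(z)+\varphi_1(w)$ on $C_m\times C_1$ satisfies
$-dd^c\varphi =\omega$. Choose $\delta\in (0,1/2)$ so small that $2f(\delta )$
exceeds all critical values of~$\varphi$. Then
\[ V=\{ \varphi\leq 2f(\delta )\},\qquad \lambda =-d^c\varphi \]
is a Weinstein domain, and a deformation retract of $C_m\times C_1$.

By Lemma~\ref{lem:morse}, the function $\varphi$ has one minimum, $m+1$
critical points of index~$1$, and above these $m$ critical points of
index~$2$. The union $H$ of the handles of index at most $1$ retracts onto the
one-point union of the skeleta of $C_m$ and~$C_1$. Hence the inclusion
$H\subset V$ induces the natural map
\[ \pi_1(H)=\pi_1(C_m)*\pi_1(C_1)\longrightarrow
\pi_1(C_m)\times\pi_1(C_1)=\pi_1(V).\]
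Its kernel is normally generated by the attaching words $q_1,\ldots ,q_m$ of
the $2$--handles of~$V$. Choose a basis $a_1,\ldots ,a_m$ of $\pi_1(C_m)$ made
up of positive loops around the punctures, and let $t$ be the positive
generator of $\pi_1(C_1)$.

Next we add the discs. Put $p=z^m-1$ and $v=w-1$. The set $\{ |p|<1/2\}$ has
$m$ components, and $p$ is a coordinate on each of them. Where $0<|p|,|v|<1/2$
we have
\[ \varphi =f(|p|)+f(|v|),\qquad
\lambda =\frac{|p|^2-1}{2}\, d\arg p+\frac{|v|^2-1}{2}\, d\arg v.\]
The set
\[ \{ (z,w)\in\C^2\colon\ v=\overline{p},\ |p|\leq\delta\} \]
is a union of disjoint embedded discs $D_1,\ldots ,D_m$. The form $\lambda$
vanishes on each $D_j$ minus its centre, so the discs are Lagrangian. The
centres do not lie in $C_m\times C_1$, and $f$ is strictly decreasing
on~$(0,1)$. Therefore $D_j\cap V=\partial D_j$. Let $W_m$ be the result of
attaching Weinstein $2$--handles to $V$ along the~$\partial D_j$. It is
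embeddable by Lemma~\ref{lem:embed}(ii).

After a Legendrian isotopy that moves the $\partial D_j$ off the $2$--handles
of~$V$, cf.~\cite[Section~3]{dige04}, the domain $W_m$ realises a list
\[ (\pi_1(H);d_1,\ldots ,d_m,q_1,\ldots ,q_m).\]
Along $\partial D_j$ the point $z$ goes once positively around the $j$th
puncture, and $w$ goes once negatively around~$1$. So $d_j$ may be chosen in
its conjugacy class to be congruent to $a_jt^{-1}$ modulo the normal closure
of the~$q_i$. Proposition~\ref{prop:slide} allows us to replace each $d_j$ by
$x_j:=a_jt^{-1}$.

The elements $t,x_1,\ldots ,x_m$ form a basis of $\pi_1(H)$, which we thereby
identify with~$F_m$. The homomorphism $F_m\to\Z$ that sends $t$ and all $a_j$
to $1$ has kernel $N_m$ and factors through $\pi_1(V)$. Thus $q_j\in N_m$.
Since $N_m$ is the normal closure of the relators $x_1,\ldots ,x_m$, we can use
Proposition~\ref{prop:slide} again to replace each $q_j$ by~$r_j$.

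\vspace{2mm}

\noindent {\bf Proof of Theorem~\ref{thm:main}(a).}
After collapsing a maximal tree, $P$ is the complex of a presentation. Choose
an epimorphism $\pi_1(P)\to\Z$. The Euclidean algorithm, carried out by
Nielsen transformations, yields a basis $t,x_1,\ldots ,x_n$ of the free group
on the generators such that $t$ maps to $1$ and each $x_i$ to~$0$. A change of
basis does not affect the homotopy type. So we may take the presentation to be
\[ \langle t,x_1,\ldots ,x_n\mid r_1,\ldots ,r_k\rangle ,\]
where $t$ has exponent sum zero in every~$r_j$.

Let $m\geq\max\{ n,k,1\}$, and put $r_j=1$ for $k<j\leq m$. By
Proposition~\ref{prop:model} and Lemma~\ref{lem:embed}(i), an embeddable domain
realises $(F_m;x_1,\ldots ,x_m,r_1,\ldots ,r_m)$. Remove the $2$--handles
belonging to $x_1,\ldots ,x_n$ and to $r_{k+1},\ldots ,r_m$. What is left is a
Weinstein domain in $\R^4$ with the homotopy type of
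\[ \langle t,x_1,\ldots ,x_m\mid x_{n+1},\ldots ,x_m,r_1,\ldots ,r_k\rangle .\]
This complex is the wedge of $P$ with $m-n$ discs.

\section{The contact invariant}
\label{section:floer}
We collect what is needed from monopole Floer homology. Floer groups have
coefficients in $\Z/2$, and all manifolds are connected and oriented. A
cobordism $X$ from $M_-$ to $M_+$ has $\partial X=M_+\sqcup (-M_-)$.

Kronheimer and Mrowka~\cite[Sections 3 and 23--26]{krmr07} associate with a
closed $3$--manifold a group $\HM (M)=\bigoplus_{\ft}\HM (M,\ft )$, the sum
being over spin$^c$ structures. We use the completed version. A cobordism $X$,
a spin$^c$ structure $\fs$ on it, and an element $u$ of the exterior algebra
on $H_1(X)/\Tors$ determine a map
\[ \HM (u|X,\fs )\colon\HM (M_-,\fs|_{M_-})\longrightarrow
\HM (M_+,\fs|_{M_+}),\]
which is linear in~$u$. If $X$ is the composition of $X_1$ and~$X_2$, then
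\begin{equation}
\label{eq:compose}
\HM (u_2|X_2,\fs_2)\circ\HM (u_1|X_1,\fs_1)=
\sum_{\fs|_{X_i}=\fs_i}\HM (u_1u_2|X,\fs ).
\end{equation}
We omit $u$ when $u=1$, and write $\HM (X)$ for the sum over all~$\fs$. The
product cobordism defines an action of $H_1(M)/\Tors$ on $\HM (M)$. The group
$\HM (S^3)=(\Z/2)[[U]]$ has a unique nonzero element $1$ of highest degree.

Let $\alpha$ be a nondegenerate positive contact form on $M$, and $\ft_{\xi}$
the spin$^c$ structure of $\xi=\ker\alpha$. Taubes~\cite{taub10} constructed an
isomorphism, reversing the relative grading, between the embedded contact
homology of $(M,\alpha )$ and the Floer cohomology $\HM{}^*(M)$. The class of
the empty set of Reeb orbits corresponds to an element of
$\HM{}^*(M,\ft_{\xi})$. We regard this element as a linear form
\[ c_M\colon\HM (M)\longrightarrow\Z/2 .\]
It has the following properties.
\begin{itemize}
\item[(C1)] The form $c_M$ vanishes on $\HM (M,\ft )$ for $\ft\neq\ft_{\xi}$.
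\item[(C2)] For the boundary $S^3$ of an irrational ellipsoid,
$c_{S^3}(1)=1$. Indeed, there the empty set is the nonzero class of lowest
degree in embedded contact homology.
\item[(C3)] Let $X$ be an {\it exact symplectic cobordism} from
$(M_-,\alpha_-)$ to $(M_+,\alpha_+)$, that is, $X$ carries a symplectic form
$d\lambda$ with $\lambda|_{M_{\pm}}=\alpha_{\pm}$. Then
$c_{M_-}=c_{M_+}\circ\HM (X)$.
\end{itemize}
Property (C3) is due to Hutchings and
Taubes~\cite[Thm.~1.9 and Remark~1.11]{huta13}, who name the direction of a
cobordism the other way round. It is essential for us that (C3) concerns the
sum over {\it all} spin$^c$ structures on~$X$.

Contact surgery turns (C3) into the following known vanishing statement.

\begin{lem}
\label{lem:H1}
For all $\gamma\in H_1(M)$ and $y\in\HM (M)$ we have $c_M(\gamma\cdot y)=0$.
\end{lem}

\noindent {\bf Proof.}
Represent $\gamma$ by a Legendrian knot. The trace $X$ of contact
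$(-1)$--surgery along this knot is an exact symplectic cobordism from
$(M,\alpha )$ to some $(M',\alpha ')$, where we may take $\alpha '$ to be
nondegenerate. Since $\gamma =0$ in $H_1(X)$, formula (\ref{eq:compose}) gives
$\HM (X,\fs )(\gamma\cdot y)=\HM (\gamma |X,\fs )(y)=0$ for every~$\fs$. Now
apply~(C3).

\vspace{2mm}

Against this we set a nonvanishing statement that involves no contact
geometry. It is the usual count of reducible solutions; the case $k=0$ is
contained in~\cite[Prop.~39.1.2]{krmr07}.

\begin{lem}
\label{lem:reducible}
Let $X$ be a cobordism from $S^3$ to $S^3$ with $b_2(X)=0$, and let
$\gamma_1,\ldots ,\gamma_k$ be a basis of $H_1(X)/\Tors$. Then
$\HM (\gamma_1\cdots\gamma_k|X,\fs )(1)=1$ for every spin$^c$
structure~$\fs$.
\end{lem}

\noindent {\bf Proof.}
We have $\chi (X)=-2k$ and $\sigma (X)=c_1(\fs )^2=0$. So the map has degree
\[ \frac{c_1(\fs )^2-2\chi (X)-3\sigma (X)}{4}-k=0.\]
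The natural map $\HM (S^3)\to\HMb (S^3)$ is injective and commutes with
cobordism maps. It therefore suffices to show that the corresponding map on
$\HMb (S^3)$, which counts reducible solutions only, is the identity.

Use round metrics on the cylindrical ends and small regular perturbations. The
generators $\mathfrak{a}$ of $\HMb (S^3)$ correspond to the simple eigenvalues
of the perturbed Dirac operator on~$S^3$, and consecutive ones differ in degree
by~$2$. We have to evaluate the class determined by $\gamma_1\cdots\gamma_k$
on the $k$--dimensional moduli space $\mathcal{M}$ of reducible solutions with
limit $\mathfrak{a}$ at both ends.

Such a solution consists of a connection $A$ solving the abelian curvature
equation, and the projective class of a harmonic spinor whose leading term
at either end is prescribed by~$\mathfrak{a}$. As $b_2^+(X)=0$, the gauge
classes of these connections form a regular torus
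$\mathbb{T}\cong H^1(X;\R )/H^1(X;\Z )$. The holonomies along the $\gamma_i$,
taken relative to a base connection, identify $\mathbb{T}$ with $(S^1)^k$. The
class to be evaluated is the pull-back of the top class of this torus. So we
must count the points in a generic fibre of $\mathcal{M}\to\mathbb{T}$.

Consider the Dirac operator $D_A$ on the weighted spaces that just admit the
prescribed leading terms. Since
$\dim\mathcal{M}=k+2\operatorname{ind}_{\C}D_A-2$, its complex index is~$1$.
In particular $\ker D_A\neq 0$. A nonzero element of the kernel with faster
decay at one of the ends lies in a moduli space of dimension at most $k-2$,
and the images of these spaces miss a generic point of~$\mathbb{T}$. A generic
fibre of $\mathcal{M}\to\mathbb{T}$ is therefore the whole projective space of
$\ker D_A$. Being nonempty and of dimension zero, it is a single point.

\section{Doubling the complement}
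\label{section:double}
It remains to prove Theorem~\ref{thm:main}(b). Let $W\subset\R^4$ be a domain
with $b_1(W)=0$, and let $\alpha$ be a contact form on $M=\partial W$ with
$d\alpha =\omega_0|_M$. After a small perturbation of $M$ we may assume
$\alpha$ to be nondegenerate. Let $\lambda_0$ be the radial primitive
of~$\omega_0$. The form $\alpha-\lambda_0|_M$ is closed, so
\[ \int_M\alpha\wedge d\alpha =\int_M\lambda_0\wedge d\lambda_0=
\int_W\omega_0^2>0.\]
Thus $\alpha$ is positive for the boundary orientation of~$M$. Let $B$ be an
irrational ellipsoid containing $W$ in its interior, and regard
$Z=B\setminus\Int W$ as a cobordism from $M$ to $S^3=\partial B$.

Since $H^1(W)=0$ and $H_1(W)$ is finite, (\ref{eq:duality}) shows that
\begin{equation}
\label{eq:restrict}
\begin{array}{l}
H^1(Z)\longrightarrow H^1(M)\ \mbox{is an isomorphism},\\[1mm]
H^2(Z)\longrightarrow H^2(M)\ \mbox{is injective, and $H^2(Z)$ is finite.}
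\end{array}
\end{equation}
By the first statement, $\alpha-\lambda_0|_M$ extends to a closed $1$--form
$\beta$ on~$Z$. We may take $\beta$ to vanish near the simply connected
boundary component~$S^3$. The primitive $\lambda_0+\beta$ of $\omega_0$ then
makes $Z$ an exact symplectic cobordism, and (C3) gives
\begin{equation}
\label{eq:natural}
c_M=c_{S^3}\circ\HM (Z).
\end{equation}

Let $Z'$ be a copy of $Z$ with reversed orientation, regarded as a smooth
cobordism from $S^3$ to~$M$. The double $X=Z'\cup_MZ$ is a cobordism from $S^3$
to~$S^3$. By (\ref{eq:restrict}) and the Mayer--Vietoris sequence, $H^i(X)$ is
for $i=1,2$ the diagonal in $H^i(Z')\oplus H^i(Z)$. This has three
consequences:
\begin{itemize}
\item[(i)] We have $b_2(X)=0$, and a basis $\gamma_1,\ldots ,\gamma_k$ of
$H_1(M)/\Tors$ is also a basis of $H_1(X)/\Tors$.
\item[(ii)] The spin$^c$ structures on $X$ are in bijection with $H^2(Z)$.
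\item[(iii)] A spin$^c$ structure on $X$ is determined by its restriction
to~$M$, and hence by its restriction to~$Z'$.
\end{itemize}

Let $\fs$ be any spin$^c$ structure on $X$, and put
\[ y_{\fs}=\gamma_1\cdots\gamma_k\cdot\HM (Z',\fs|_{Z'})(1)\in
\HM (M,\fs|_M).\]
When $\HM (Z)(y_{\fs})$ is expanded by means of (\ref{eq:compose}), only the
term belonging to $\fs$ appears, thanks to~(iii). Using (\ref{eq:natural}),
Lemma~\ref{lem:reducible} and (C2), we find
\[ c_M(y_{\fs})=c_{S^3}\bigl( \HM (\gamma_1\cdots\gamma_k|X,\fs )(1)\bigr)
=c_{S^3}(1)=1.\]

By Lemma~\ref{lem:H1} this forces $k=0$, whence $H^1(Z)\cong H^1(M)=0$. By
(C1) it also forces $\fs|_M=\ft_{\xi}$. As $\fs$ was arbitrary, (iii) shows that
$X$ has only one spin$^c$ structure, and (ii) gives $H^2(Z)=0$. Finally,
(\ref{eq:duality}) translates these two conclusions into $H_2(W)=0$ and
$H_1(W)=0$. Since $H_3(W)=0$ for every domain in $\R^4$, we see that $W$ is
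acyclic, and Theorem~\ref{thm:main} is proved.

\end{document}
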